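# Factorization of the p-adic étale cohomology of the Drinfeld tower with many legs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $F\neq\mathbf Q_p$, the mod $p$ cohomology of the Drinfeld tower produces non-admissible representations of $\mathrm{GL}_2(F)$. We show that admissibility returns when the tower, a space of shtukas with one leg, is replaced by the space with a large even number of legs. Let $\rho$ be a two-dimensional Galois representation of $F$ with irreducible reduction. In top degree, the $\rho$-part of the étale cohomology of this space is the tensor product of an admissible representation $\Pi(\rho)$ and its transpose-inverse. The representation $\Pi(\rho)$ has an explicit Kirillov model and determines $\rho$. The proof is local. We assume that the unramified quadratic extension of $F$ does not contain $\mu_p$.

## Introduction

In [CDN], Colmez, Dospinescu and Nizioł express the $p$-adic étale cohomology of the Drinfeld tower over $\mathbf Q_p$ through the $p$-adic local Langlands correspondence. For $F\ne\mathbf Q_p$ they find that, modulo $p$, the multiplicity space of a two-dimensional Galois representation need not be admissible [CDN, th. 0.4]. This leaves open whether some local space realizes a correspondence for $\mathrm{GL}_2(F)$ in its étale cohomology.

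In this article we exhibit such a space. Its cohomology factorizes in the way Kottwitz's conjecture predicts for $\ell\neq p$.

### 0.1. The main results

Let $F/\mathbf Q_p$ have degree $d$ and residue field $\mathbf F_q$, and let $F'$ be its unramified quadratic extension. **We assume $\mu_p\not\subset F'$.** This holds, for example, if $F$ is unramified and $p>2$. Put $G=\mathrm{GL}_2(F)$, $P=\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$, $N=\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ and $\iota(g)={}^tg^{-1}$. Fix a finite field $k\supset\mathbf F_{q^2}$ and a complete algebraically closed nonarchimedean field $C\supset k$. All spaces are over $C$.

- $\mathrm{Div}^r$ is the space of effective divisors of degree $r$ on the Fargues–Fontaine curve $X$ of $F$. We write $B_r=H^0(\mathcal O(r))$.
- $\mathcal M_r$ is the space of injections of $\mathcal O^2$ into the semistable bundle of rank $2$ and degree $r$. The determinant maps it to $\mathrm{Div}^r$. For $r=1$ the fibres are the Drinfeld tower at infinite level. For $r=2m$,
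$$\mathcal M_{2m}=\{g\in \mathrm M_2(B_m):\det g\ne0\},$$
and $(g_1,g_2)\in G\times G$ acts by $g\mapsto g_2gg_1^{-1}$.
- $\bar\rho=\mathrm{Ind}_{F'}^F\chi$ is irreducible, with $\chi$ valued in $k^*$. After enlarging $k$, every absolutely irreducible two-dimensional mod $p$ representation of $\mathcal G_F=\mathrm{Gal}(\bar F/F)$ has this form.
- $\rho$ is a deformation of $\bar\rho$ to an Artinian local $W(k)$-algebra $A$ with residue field $k$. It is a local system on $\mathrm{Div}^1$. Its symmetric power is $\rho^{(r)}=(\Sigma_*\rho^{\boxtimes r})^{\mathfrak S_r}$, where $\Sigma:(\mathrm{Div}^1)^r\to\mathrm{Div}^r$ is the sum.

**Theorem 0.1.** *Fix $m$ large enough in terms of $d$. There is a character $\delta:F^*\to\mathbf Z_p^*$ such that the following holds for every $\rho$.*

(i) *$H^i_{\text{ét},c}(\mathcal M_{2m},\rho^{(2m)})=0$ for $i>6m-3d$.*

(ii) *There is an isomorphism of $A[G\times G]$-modules*
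$$H^{6m-3d}_{\text{ét},c}(\mathcal M_{2m},\rho^{(2m)})\simeq(\Pi(\rho)\otimes\delta\circ\det)\boxtimes_A(\Pi(\rho)\otimes\delta\circ\det)^\iota ,$$
*where $\Pi(\rho)$ is a nonzero smooth admissible representation of $G$. It is flat over $A$ and compatible with change of $A$.*

In §2.2 we define a representation $\mathrm{Kir}(\rho)$ of $P$ as a Fourier transform of $\rho^{(d)}$.

**Theorem 0.2.** *We have $\Pi(\rho)|_P\simeq\mathrm{Kir}(\rho)$ and $\mathrm{End}_P\,\Pi(\rho)=A$. If $\Pi(\rho)\simeq\Pi(\rho')$, then $\rho\simeq\rho'$.*

**Corollary 0.3.** *Let $L/\mathbf Q_p$ be finite with residue field $k$, and let $\rho:\mathcal G_F\to\mathrm{GL}_2(\mathcal O_L)$ have reduction as above. Then $\Pi=L\otimes\varprojlim\Pi(\rho/p^n)$ is an admissible unitary Banach representation of $G$ which determines $\rho$. Up to the twist by $\delta$,*
$$L\otimes\varprojlim_n H^{6m-3d}_{\text{ét},c}\big(\mathcal M_{2m},(\rho/p^n)^{(2m)}\big)\simeq\Pi\,\widehat\boxtimes\,\Pi^\iota .$$

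**Remark 0.4.** (i) For $F=\mathbf Q_p$, $\mathrm{Kir}(\rho)$ is a geometric form of Colmez's $\widetilde D/\widetilde D^+$ [Col2]. For general $F$, the construction of [CEGGPS] is global. The sheaf $\bar\rho^{(d)}$ underlies the multivariable $(\varphi,\mathcal O_F^*)$-modules of [BHHMS]. For $F$ unramified quadratic, [BHHKMSS] extract from it a smooth representation of $P$, which they hope is the restriction of a representation of $G$.

(ii) We treat only an even number of legs and the top degree. We do not compare $\Pi(\rho)$ with completed cohomology. The restriction of $\Pi(\rho)$ to $P$ is independent of $m$, but we do not prove this for the action of all of $G$.

### 0.2. Ingredients of the proof

The model is geometric Langlands theory on a curve: the Whittaker sheaves of Drinfeld and Laumon [Dr, Lau], the averaging functors of [FGV], and Lysenko's Rankin–Selberg method [Ly1]. Those arguments rest on perverse sheaves and Artin–Schreier sheaves, which are not available here. We use three tools.

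- **A Fourier transform with coefficients in $W(\mathcal O^+)$** (§1). Its kernel is the tautological character of $1+\mathcal O^{\circ\circ}$, and a bundle $\omega$ of degree $d$ plays the role of the canonical bundle. The $\ell$-adic Fourier transform on Banach–Colmez spaces is due to Anschütz and Le Bras [AL].
- **Reciprocity for Gauss sums** (§2). As $\bar\rho$ is dihedral, its Whittaker sheaf is a theta function, as in [We, Ly2]. Poisson summation shows that it does not depend on the line subbundle used to define it.
- **Bounds on cohomological degrees** (§3). These replace perversity. We construct comparison maps for every $\rho$ and bound their cones modulo $\mathfrak m_A$, where reciprocity applies.

The theorems are deduced in §4. Throughout, $\kappa$ denotes constants depending only on $d$.

## 1. Fourier transform on Banach–Colmez spaces

We use [Fa] and [FS, ch. II] for the curve, $\mathrm{Div}^r$ and Banach–Colmez spaces. The groups $H^0$ and $\mathrm{Ext}^1$ of sheaves on $X$ are viewed as v-sheaves. We often omit $\otimes$ when one factor is a line bundle.

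### 1.1. Coefficients

For a pseudo-uniformizer $\varpi$ of $C$, put $\mathbb O=A\otimes_{W(k)}W(\mathcal O^+)/[\varpi]$ and $\Lambda=\mathbb O(C)$. We work with almost modules relative to $([\varpi^{1/p^\infty}])$.

For a small v-stack $Y$, let $\mathbf D(Y)$ be the category of complexes of v-sheaves of $\mathbb O$-modules that are quasi-coherent on totally disconnected spaces. Its unit is written $1$. For $A=k$ these are the discrete objects of Mann's formalism [Man]. Equivariant objects are objects on quotient stacks. On the classifying stack of a $p$-adic Lie group they are complexes of smooth representations.

We write $\int_Y$ or $\int_{y\in Y}$ for direct image with compact support, the remaining variables being parameters. The maps involved are representable in locally spatial diamonds, partially proper, and of finite cohomological dimension. Locally on the base, $\int_Y$ is the colimit over relatively compact $V\subset Y$ of the fibres of $R\Gamma(\overline V,-)\to R\Gamma(\overline V\smallsetminus V,-)$. So it preserves $\mathbf D$ and computes compactly supported étale cohomology (compare [PY]).

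It satisfies base change, the projection formula and excision. Isomorphisms and degree bounds can be tested at geometric points. For $A=k$ these facts come from [Man, ch. 3], and the general case follows by filtering $A$. The same filtration gives
$$\mathcal H^i(\mathcal G\otimes^L_Ak)=0\ \Longrightarrow\ \mathcal H^i(\mathcal G)=0.\tag{1.1}$$

Write $\mathrm{cd}\,Y\le a$ if $\int_Y$ raises degrees by at most $a$. Such bounds pass to locally closed subspaces and add in fibrations. We need the following.

- A rigid variety over an untilt has $\mathrm{cd}\le2\dim$. Hence $\mathrm{cd}\le2j$ for $B_j$, and for $H^0$ of a torsion sheaf of length $j$.
- A perfectoid polydisc of dimension $j$ has $\mathrm{cd}\le j$, since its Berkovich space has dimension $j$ and its residue fields are perfectoid.
- $\mathrm{cd}\,\mathrm{Div}^j\le 2j+\kappa$, since $\mathrm{Div}^j=(B_j\smallsetminus0)/F^*$.
- $\mathrm{cd}\,\mathrm{Div}^1\le2$, since $\mathrm{Div}^1$ is finite étale over the quotient of a perfectoid curve by $\mathbf Z_p^*$. By surjectivity of the trace of $\Sigma$, the space of reduced divisors of degree $j$ then has $\mathrm{cd}\le2j$.

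Our constructions are compatible with changing $\varpi$, and a subscript $\infty$ denotes the colimit over $\varpi$. Thus $\mathbb O_\infty=A\otimes W(\mathcal O)/W(\mathcal O^{\circ\circ})$. Its cohomology is recovered from the almost cohomology by tensoring with $([\varpi^{1/p^\infty}])$. If $\varphi$ is the $|k|$-Frobenius, there is an exact sequence
$$0\to A\to\mathbb O_\infty\xrightarrow{\varphi-1}\mathbb O_\infty\to0.\tag{1.2}$$
Call a module with Frobenius *standard* if it has the form $(V\otimes_A\Lambda_\infty,1\otimes\varphi)$. Then $\varphi-1$ is surjective with kernel $V$. By the five lemma, extensions of standard modules are standard.

### 1.2. The character

Let $\omega$ be the pullback of $\mathcal O(1)$ from the curve of $\mathbf Q_p$. It has degree $d$, and
$$B_\omega:=H^0(\omega)=F\otimes_{\mathbf Q_p}(1+\mathcal O^{\circ\circ})$$
is a perfectoid polydisc of dimension $d$. The trace and the Teichmüller lift define a character $\psi:B_\omega\to\mathbb O^*$. So a $B_\omega$-torsor $\Theta$ gives an invertible $\mathbb O$-module $\Psi(\Theta)$. If $\tau$ is an $F$-torsor and $\eta\in B_\omega$, we write $\eta\tau$ for the pushout of $\tau$ along $\eta$.

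**Lemma 1.3.** (i) $\int_{\eta\in B_\omega}\Psi(\eta\tau)\simeq(\int_\tau1)[-d]$.

(ii) $\int_\Theta1\simeq\int_{u\in F}\Psi(u\Theta)[-d]$.

(iii) *Over any base, $\mathcal G\mapsto\int_\eta\mathcal G\otimes\Psi(\eta\tau)$ is an equivalence from bounded below complexes on $B_\omega$ to bounded below complexes of smooth representations of $F$. Its inverse $V\mapsto\widehat V$ does not raise degrees.*

*Proof.* For (i) and (ii), dual bases of $F$ reduce us to $d=1$. Then $B_\omega$ is a disc with coordinate $x$, and $\int_{B_\omega}1$ is the fibre of restriction from $\mathbf P^1$ to $\{|x|\ge1\}$. It lies in degree $1$, where it equals
$$\Lambda\otimes\varinjlim_n\mathbf Z((T_n))/\mathbf Z[[T_n]],\qquad T_n=\psi^{1/p^n}-1.$$
The Amice transform $z\mapsto(u\mapsto\mathrm{res}(\psi^uz\,d\psi/\psi))$ identifies this with $C_c^\infty(\mathbf Q_p,\Lambda)$ [Col1, ch. IV]. It turns multiplication by $\psi^u$ into translation by $u$. By invariance of the residue, it turns translation by $\eta$ into multiplication by $\psi(-u\eta)$. This gives (i) and (ii).

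For (iii), put $V_F=\varinjlim_iR\Gamma(p^{-i}\mathcal O_F,V)$, with corestrictions as transition maps, and $\widehat V=(V\otimes\Psi(-\eta\tau))_F[d]$. Since $(V\otimes C_c^\infty(F))_F=V$, one composite is the identity by (i).

For the other composite, $\Psi(\eta\tau)_F$ equals $1[-d]$ at $\eta=0$. It is almost zero at $\eta\ne0$: for $A=k$ and suitable $u\in\mathcal O_F$, its $i$-th term is killed by $\psi(p^{-i}u\eta)-1$, whose absolute value tends to $1$. ∎

### 1.3. Orthogonality

Call a coherent sheaf $\mathcal F$ on $X$ *large* if it is a successive extension of torsion sheaves and line bundles of degree $>d$. For $\xi\in\mathrm{Ext}^1(\mathcal F,\omega)$ and $v\in H^0(\mathcal F)$, let $\langle\xi,v\rangle$ be the $B_\omega$-torsor of lifts of $v$ to the extension $\xi$. This pairing is bi-additive. For $\mathcal F$ torsion it is the torsor of meromorphic sections of $\omega$ with polar part $\xi v$, so $\xi$ and $v$ play symmetric roles.

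If $T$ is a torsor under a group $H$ and $\int_H1$ is invertible, the isomorphism $T\times T\simeq T\times H$ gives $\int_T1\simeq\int_H1$. We use this without comment.

**Proposition 1.4.** *Over a geometric point, let $\mathcal F$ be large and let $\mathcal L$ be a line bundle of degree $>d$.*

(i) *$\int_{H^0(\mathcal F)}1$ is free of rank one, in degree $2\deg\mathcal F-d\,\mathrm{rk}\,\mathcal F$. If $\xi\neq0$, then $\int_v\Psi\langle\xi,v\rangle=0$.*

(ii) *$\int_{\mathrm{Ext}^1(\mathcal L,\omega)}1$ is free of rank one, in degree $2\deg\mathcal L-d$. If $v\ne0$, then $\int_\xi\Psi\langle\xi,v\rangle=0$.*

*Proof.* (i) The statement is stable under extensions. Indeed, either $\xi$ is nonzero on the subsheaf and the fibre integrals vanish, or $\xi$ comes from the quotient. Two cases remain.

Suppose $\mathcal F$ has length one. Then $\int_{\mathbf A^1}1=\mathbb O(-1)[-2]$ by primitive comparison for $\mathbf P^1$. For $\xi\ne0$, pushing forward lets us assume $F=\mathbf Q_p$ and $\mathcal F=\mathcal O(1)/t\mathcal O$. Then $\xi$ is the pushout of $0\to\mathcal O\to\mathcal O(1)\to\mathcal F\to0$ by some $\eta\in B_\omega\smallsetminus\mathbf Q_pt$.

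Up to shift, our integral is the stalk at $-\eta$ of $\widehat V$, where $V=\int_{B_\omega}1$ and $u\in\mathbf Q_p$ acts by translation by $ut$. By Lemma 1.3(ii), $\widehat V$ is supported on $\mathbf Q_pt$, so this stalk vanishes.

Suppose $\mathcal F$ is a line bundle of degree $d+1$. It is an extension $\xi_0$ of a length one sheaf by $\omega$, and $\xi$ is the pullback of a class $\tilde\xi$, unique modulo $F\xi_0$. By Lemma 1.3(ii) the integral is
$$\int_{u\in F}\int_{a\in\mathbf A^1}\Psi\langle\tilde\xi+u\xi_0,a\rangle[-d],$$
and the first case applies.

(ii) Choose a divisor $E$ of degree $>\deg\mathcal L$. The map $\mathrm{Ext}^1(\mathcal L|_E,\omega)\to\mathrm{Ext}^1(\mathcal L,\omega)$ is a torsor under $H^0(\mathcal L^{-1}\omega(E))$, and $v|_E\neq0$ if $v\ne 0$. Apply (i). ∎

These rank one modules are defined over $W(\mathcal O_C)$ and carry a bijective Frobenius. So automorphisms of $\mathcal F$ or $\mathcal L$ act on them through $\mathbf Z_p^*$. **We write $\approx$ for an isomorphism up to twist by a $\mathbf Z_p^*$-valued character independent of $A$, $\rho$ and $\varpi$.**

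**Lemma 1.5.** *Let $U=H^0(\mathcal T)$, with $\mathcal T$ torsion, act on $Y$, and let $\mathcal G\in\mathbf D(Y)$.*

(i) *If $\mathcal G$ transforms under $U$ by $\Psi\langle\xi,\cdot\rangle$ with $\xi\neq0$, then $\int_Y\mathcal G=0$.*

(ii) *If $\mathcal G$ is equivariant, then $U$ acts trivially on $\int_Y\mathcal G$.*

*Proof.* Compute the integral of $\mathcal G$ over $U\times Y$ before and after the substitution $(u,y)\mapsto(u,uy)$, and cancel the invertible factor $\int_U1$. ∎

**Lemma 1.6.** *For $A=k$, we have $H^2(\mathrm{Div}^1,\mathbb O(2))=0$.*

*Proof.* The space $B_1$ is the Lubin–Tate disc. With $\widetilde E=k((x^{1/p^\infty}))$ we have $\int_{B_1\smallsetminus0}1=(\widetilde E/\widetilde E^{\circ\circ})\otimes\Lambda[-1]$. Hence
$$R\Gamma(\mathrm{Div}^1,\mathbb O(2))=R\Gamma\big(F^*,(\widetilde E/\widetilde E^{\circ\circ})(2)\big)\otimes\Lambda .$$
A uniformizer acts topologically nilpotently on $\widetilde E^{\circ\circ}(2)$, which therefore has no cohomology. What remains is the Herr complex, which computes $R\Gamma(\mathcal G_F,k(2))$. Its $H^2$ vanishes by Tate duality, because $\mu_p\not\subset F$. ∎

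## 2. Whittaker sheaves

### 2.1. Symmetric powers

We write $\rho(E)$ for the sheaf $\rho^{(j)}\otimes_A\mathbb O$ in the variable $E\in\mathrm{Div}^j$. The stalk of $\rho^{(j)}$ at $\sum a_ix_i$ is the tensor product of the divided powers $\Gamma^{a_i}\rho_{x_i}$. For a section $f$ of a line bundle, $\rho(f)$ means $\rho(\mathrm{div}f)$. All sheaves defined through $\mathrm{div}f$ are extended by zero at $f=0$.

**Lemma 2.1.** *Fix a divisor $D$ over a geometric point. The natural map $\rho(D+E)\to\rho(D)\otimes\rho(E)$ of sheaves in $E$ is injective. Its cokernel is a successive extension of the sheaves $\rho(D+E-2e)$ on $\{E\ge e\}$, for $0<e\le D$.*

*Proof.* Let $D=ax$, and trivialize $\det\rho_x$. Contraction with the determinant gives
$$0\to\rho(ax+E)\to\rho(ax)\otimes\rho(E)\to\rho((a-1)x)\otimes\rho(E-x)\to0 .$$
On stalks this is dual to the sequence $0\to S^{a-1}\otimes S^{b-1}\to S^a\otimes S^b\to S^{a+b}\to0$ of binary forms, which is exact over any ring. Induct on $a$, then on the number of points of $D$. ∎

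Let $U^1=\ker(\mathrm{Nm}:F'^*\to F^*)$. By our assumption $U^1\simeq\mu_{q+1}\times\mathbf Z_p^d$. The character $\chi$ is nontrivial on $\mu_{q+1}$, since $\bar\rho$ is irreducible.

Let $X'$ be the curve of $F'$. The sheaf $\bar\rho^{(j)}$ is the direct image of $\chi^{(j)}$. By geometric class field theory [Fa], $\chi^{(j)}$ is associated with the $F'^*$-torsor of equations of divisors on $X'$.

For a line bundle $\mathcal L$ over a geometric point, there are two classes of pairs $(\mathcal L',\ \mathrm{Nm}\,\mathcal L'\simeq\mathcal L)$, each with automorphism group $U^1$. The map $\mathrm{Nm}:H^0(\mathcal L')\to H^0(\mathcal L)$ is proper: it is homogeneous, only $0$ maps to $0$, and punctured Banach–Colmez spaces are proper modulo a uniformizer. We obtain, on $H^0(\mathcal L)$,
$$\bar\rho(f)\simeq\bigoplus_{\mathcal L'}R\Gamma(U^1,\chi\otimes\mathrm{Nm}_!1).\tag{2.2}$$
Both sides vanish at $0$.

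If $\deg\mathcal L>2d$, then $\int_{H^0(\mathcal L')}1$ has rank one, by Proposition 1.4 for $F'$. The group $U^1$ acts trivially on it. Indeed, the action extends to the automorphism group of the direct image of $\mathcal L'$ on $X$, an inner form of $G$ whose commutator subgroup contains $U^1$. With (1.1), this gives
$$\int_{B_j}\rho(f)=0\quad\text{for }j>2d.\tag{2.3}$$

### 2.2. The Kirillov model

Let $\mathcal L$ be a line subbundle of a rank two bundle $\mathcal E$, with quotient $\mathcal J$. Put $j(\mathcal E,\mathcal L)=\deg(\mathcal L^{-1}\mathcal J\omega)$. For $f\in H^0(\mathcal L^{-1}\mathcal J\omega)$, let $\Theta_f$ be the $B_\omega$-torsor of lifts of $f$ to $\mathcal L^{-1}\mathcal E\omega$. The *Whittaker sheaf* is
$$\mathcal K(\mathcal E,\mathcal L)=\int_f\rho(f)\otimes\Psi(\Theta_f)\,[j(\mathcal E,\mathcal L)].$$
In particular $\mathcal K(\mathcal O^2,\mathcal O)$ is a complex of smooth representations of $P$.

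**Proposition 2.4.** (i) *$\mathcal K(\mathcal O^2,\mathcal O)=\mathrm{Kir}(\rho)\otimes_A\Lambda$, in degree $0$. Here $\mathrm{Kir}(\rho)$ is a nonzero smooth $A[P]$-module, flat over $A$ and compatible with change of $A$.*

(ii) *If $\mathrm{Kir}(\rho)\simeq\mathrm{Kir}(\rho')$, then $\rho\simeq\rho'$. The space $\mathrm{Hom}_P(\mathrm{Kir}(\bar\rho),\mathrm{Kir}(\bar\rho'))$ is $k$ if $\bar\rho\simeq\bar\rho'$, and $0$ otherwise.*

(iii) *The functor $M\mapsto M\otimes_A\mathrm{Kir}(\rho)$ is fully faithful on $A$-modules.*

*Proof.* (i) All the data are defined over $k$, so the Frobenius $\varphi_C$ of $C/k$ acts on $\mathcal K_\infty$.

Suppose $A=k$. Since $\mathrm{cd}\,B_\omega\le d$, the complex $\mathcal K$ lies in degrees $\le0$. In (2.2) for $\mathcal L=\omega$, the bundle $\mathcal L'$ has slope $1/2$ over $\mathbf Q_p$. So $H^0(\mathcal L')$ is a perfectoid polydisc of dimension $d$, defined over $k$. By the computation in Lemma 1.3, its compactly supported cohomology lies in degree $d$ and is standard.

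Hence $\mathcal K$ also lies in degrees $\ge0$, and $\mathcal K_\infty$ is standard. For general $A$, dévissage shows that $\mathcal K_\infty$ is flat, standard and in degree $0$. We define $\mathrm{Kir}(\rho)=\mathcal K_\infty^{\varphi_C=1}$. It is nonzero by Lemma 1.3(iii).

(ii) By Lemma 1.3(iii), a $P$-map $\mathrm{Kir}(\rho)\to\mathrm{Kir}(\rho')$ amounts to a map $\rho^{(d)}\otimes\mathbb O_\infty\to\rho'^{(d)}\otimes\mathbb O_\infty$ on $(B_\omega\smallsetminus0)/F^*=\mathrm{Div}^d$ that commutes with $\varphi_C$. The Frobenius of $\mathrm{Div}^d$ over $k$ is the identity, so on this space $\varphi_C$ is the absolute Frobenius. By (1.2), the map comes from a map $\rho^{(d)}\to\rho'^{(d)}$.

Restrict it to the divisors $x+D_0$, with $D_0$ fixed and $x\notin D_0$. The covers of $\mathrm{Div}^1$ given by finite extensions of $F$ are homeomorphic to Fargues–Fontaine curves. They stay connected when finitely many classical points are removed. So we get a $\mathcal G_F$-map between multiples of $\rho$ and of $\rho'$, and the first claim follows from Krull–Schmidt.

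Moving each point in turn shows that, for $A=k$, the map is a scalar or zero on the locus of reduced divisors. As $\bar\rho'^{(d)}$ has no section supported off that locus, the second claim follows.

(iii) By (ii), $\mathrm{Hom}_P(\mathrm{Kir}(\rho),M\otimes\mathrm{Kir}(\rho))=M$ when $\mathfrak m_AM=0$. The five lemma extends this to every $M$. ∎

### 2.3. Reciprocity

**Proposition 2.5.** *Let $A=k$, and let $Y$ be a v-stack over a geometric point. Let $\mathcal L_1,\mathcal L_2$ be line subbundles of a rank two bundle $\mathcal E$ on $X_Y$, and put $j_i=j(\mathcal E,\mathcal L_i)$. Suppose that $\mathcal L_1$, $\mathcal L_2$ and $\det\mathcal E$ are pulled back from the point, that $j_1>j_2\ge0$, and that $j_1\ge2d+4$. Then $\mathcal K(\mathcal E,\mathcal L_1)\simeq\mathcal K(\mathcal E,\mathcal L_2)$ in $\mathbf D(Y)$.*

*Proof.* Put $\mathcal J_i=\mathcal E/\mathcal L_i$. Fix $\mathcal N$ on $X'$ with $\mathrm{Nm}\,\mathcal N\simeq\omega\det\mathcal E^{-1}$, and set
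$$\theta_i=\int_{y\in H^0(\mathcal N\mathcal J_i)}\Psi(\Theta_{\mathrm{Nm}\,y}).$$
By (2.2), it suffices to find a $U^1$-equivariant isomorphism $\theta_1[j_1]\simeq\theta_2[j_2]$.

• *Step 1: Poisson summation.* The map $c:\mathcal L_2\to\mathcal J_1$ is nonzero at each point of $Y$, since $\deg\mathcal L_1\ne\deg\mathcal L_2$. Its divisor $E$ has degree $n=(j_1+j_2)/2-d\ge2$. Over $E$ the two subbundles coincide. So both spaces $H^0(\mathcal N\mathcal J_i)$ map to
$$T=H^0(\mathcal N\mathcal J_1|_E)=H^0(\mathcal N\mathcal J_2|_E).$$

The subbundle $\mathcal L_2$ splits $\mathcal E\to\mathcal J_1$ meromorphically. The polar part of this splitting gives an isomorphism $\lambda:\mathrm{Nm}(\mathcal N\mathcal J_1)|_E\simeq\omega(E)|_E$. For $t\in T$, let $Q(t)$ be the torsor of sections of $\omega(E)$ with polar part $\lambda\,\mathrm{Nm}\,t$. With the appropriate sign for $\lambda$, we have $\Theta_{\mathrm{Nm}\,y_1}=Q(y_1)$.

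The meromorphic projections onto $\mathcal L_1$ and $\mathcal L_2$ add up to the identity, so their polar parts are opposite. Hence $\Theta_{\mathrm{Nm}\,y_2}=-Q(y_2)$.

Let $b$ be the bilinear form of $Q$. Then $b(\cdot,t)$, on $H^0(\mathcal N\mathcal J_1)$, is the pairing over $F'$ with the conjugate of the boundary of $t$ for the sequence
$$0\to\mathcal N\mathcal L_1\to\mathcal N\mathcal J_2\to\mathcal N\mathcal J_2|_E\to0 .$$
This class vanishes exactly on $H^0(\mathcal N\mathcal J_2)$, which injects into $T$ because $\deg\mathcal N\mathcal L_1=2d-j_1<0$.

Now integrate $\Psi$ of
$$b(y,t)-Q(t)=Q(y)-Q(t-y)$$
over $(y,t)\in H^0(\mathcal N\mathcal J_1)\times T$. Proposition 1.4 for $F'$ gives
$$\theta_2[2d-2j_1]\simeq\theta_1\otimes\Gamma,\qquad\Gamma=\int_T\Psi(-Q(t)).$$
It remains to show that $\Gamma\simeq1[-2n]$, with trivial action of $U^1$.

• *Step 2: the Gauss sum.* The complex $\Gamma$ is defined on the space $Z$ of pairs $(c,\lambda)$. This is a torsor over $B_n\smallsetminus0$ under the connected group $H^0(\mathcal O_E)^*$.

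Pass to the v-cover on which $E$ is the image of a divisor $E'=x'_1+\dots+x'_n$ of $X'$. The subgroup $T'\subset T$ of sections vanishing on $E'$ is its own orthogonal, and $Q$ is trivial on it. By Proposition 1.4, restriction to $T'$ is an isomorphism $\Gamma\simeq\int_{T'}1$. The right side is a product of Tate twists, in degree $2n$. The group $U^1$ acts trivially on it, since it acts by homotheties on the lines that filter $T'$.

Frobenius changes $Q(t)$ into $|k|\,Q(t)=Q(|k|^{1/2}t)$, so $\Gamma_\infty$ has a Frobenius. By the description on the cover, its invariants form a rank one $k$-local system $\mathbb L$ on $Z$, and $\Gamma=\mathbb L\otimes\mathbb O[-2n]$.

The descent datum of $\mathbb L$ along the cover is locally constant, hence independent of $\lambda$. So $\mathbb L$ comes from $B_n\smallsetminus0$. For $\ell\neq p$, the space $B_n$ is $\ell$-adically acyclic and smooth of dimension $n\geq2$ [FS, II.3, V.2]. Therefore $H^1(B_n\smallsetminus0,k^*)=0$, and $\mathbb L$ is trivial. ∎

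## 3. Bounds on degrees

In this section $D$ is a divisor of degree $d$ over a geometric point. "Constant" means pulled back from that point.

### 3.1. Sections without zeros

**Lemma 3.1.** *Let $A=k$. Let $\mathcal V$, on $X_Y$, be an extension of two constant line bundles with degrees in $[m-d,m]$. Let $v$ be a nowhere vanishing section of $\mathcal V|_D$. Let $V\to Y$ be the space of sections $s$ with $s|_D=v$, and $\partial V$ the locus where $s$ has a zero. Put $b=2\deg\mathcal V-6d$.*

*For $m$ large, $\int_V1\simeq1[-b]$. Moreover $\int_{\partial V}1$ is a finite successive extension of constant complexes in degrees $\le b-3$ and of complexes in degrees $\le3m+\kappa$.*

*Proof.* The first claim is Proposition 1.4.

For the second we use inclusion–exclusion. The map $z:\{(x,s):s(x)=0\}\to\partial V$ is proper and surjective, with finite fibres. So the Koszul complex
$$z_*k\to\textstyle\bigwedge^2z_*k\to\cdots$$
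resolves $k$. Its $a$-th term, for $1\le a\le m$, contributes
$$\int_E\mathrm{sgn}\otimes\int_{V_E}1\,[1-a].$$
Here $E$ runs over reduced divisors of degree $a$ disjoint from $D$, and $V_E=\{s\in V:s|_E=0\}$.

Suppose $a<m-3d$. Then $V_E$ is a tower of two torsors under $H^0$ of large line bundles that depend only on $E$. So the contribution is constant, in degrees $\le(b-4a)+2a+(a-1)=b-a-1$. For $a=1$ we have $\int_{V_E}1=\mathbb O(2)[4-b]$, and Lemma 1.6 improves the bound to $b-3$.

Suppose $a\ge m-3d$. Then the fibres $V_E$ have $\mathrm{cd}\le\kappa$, so the contribution lies in degrees $\le3m+\kappa$. ∎

### 3.2. Modifications

For $\mathcal E$ of rank two, let $\mathrm{Hk}_D$ be the proper space of modifications $h:\mathcal E\hookrightarrow\mathcal E_h$ with $\mathrm{div}\det h=D$. A line subbundle $\mathcal L\subset\mathcal E$ stratifies $\mathrm{Hk}_D$ by the loci $S_e(\mathcal L)$, for $0\le e\le D$, on which the saturation of $\mathcal L$ is $\mathcal L(e)$.

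Let $x$ have multiplicities $a$ in $D$ and $i$ in $e$. Let $z$ be a uniformizer at $x$, and let $u_1,u_2$ be a local basis of $\mathcal E$ with $u_1\in\mathcal L$. On $S_e(\mathcal L)$, the bundle $\mathcal E_h$ has the local basis
$$z^{-i}u_1,\qquad z^{i-a}(u_2+z^{-i}\beta u_1),\qquad\beta\in B^+_{\mathrm{dR}}/z^{a-i}.\tag{3.2}$$
So $S_e(\mathcal L)$ is a tower of $d-\deg e$ affine lines.

**Lemma 3.3.** *With $j=j(\mathcal E,\mathcal L)$, and $f,\Theta_f$ as in §2.2,*
$$\int_{h\in S_e(\mathcal L)}\mathcal K(\mathcal E_h,\mathcal L(e))\approx\int_{\mathrm{div}f\ge e}\rho(D+\mathrm{div}f-2e)\otimes\Psi(\Theta_f)\,[j-d].$$
*For $e=0$ and $j>d$, this holds in families over $\mathrm{Div}^d$.*

*Proof.* On the left, $f$ runs over $H^0(\mathcal L^{-1}\mathcal J\omega(D-2e))$. Adding $\beta'$ to $\beta$ changes $\Theta_f$ by the torsor with polar part $z^{-i}\beta'f$. By Proposition 1.4, the integral over $h$ is supported on the regular $f$ that vanish on $e$. For these $f$, the torsors $\Theta_f$ of $\mathcal E$ and of $\mathcal E_h$ agree. The total shift is $(j+d-2\deg e)-2(d-\deg e)=j-d$.

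For $e=0$ the stratum is, in families, a torsor under $\mathrm{Ext}^1(\mathcal J(D)/\mathcal J,\mathcal L)$, and the same argument works. This group is the kernel of the surjection $\mathrm{Ext}^1(\mathcal J(D),\mathcal L)\to\mathrm{Ext}^1(\mathcal J,\mathcal L)$. By Proposition 1.4(ii), its integral is $\approx1[-2d]$. ∎

### 3.3. The main estimate

From now on $\mathcal E=\mathcal O(m)^2$, and $\mathcal L_0$ is the line subbundle fixed by $N\simeq F$. In this subsection $A=k$. Fix a stratum $S=S_c(\mathcal L_0)$. For an $N$-equivariant complex $\mathcal G$ on $S$, put
$$W(\mathcal G)=\Big(\int_S\mathcal K(\mathcal E_h,\mathcal L_0(c))\otimes\mathcal G\Big)^{\wedge}\in\mathbf D(B_\omega).$$
The functor $W$ raises degrees by at most $\kappa$. By Lemma 3.3 with $j=d$, **the complex $W(1)$ is a sheaf in degree $0$.**

The group $U=H^0(\mathcal O_{2D})$ acts by upper unipotent matrices near $D$. It acts on $S$, on $\mathcal E|_D$ and on $\mathcal E_h|_D$, and $N$ acts on these through $U$.

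**Lemma 3.4.** *Let $Y\to S$ be $U$-equivariant, with $\mathrm{cd}\,Y\le2\dim S+y$. Then $W(\int_{Y/S}1)$ lies in degrees $\le y$.*

*Proof.* Here $f\in H^0(\omega(D-2c))$, and $\Theta_f$ is the torsor with polar part $z^{-i}\beta f$. An element $u\in U$ adds $u$ to $z^{-i}\beta$.

If $f$ has a pole, then $\int_Y\Psi(\Theta_f)=0$ by Lemma 1.5(i).

If $f\in B_\omega$, then $\Theta_f$ is $U$-equivariant, and the action of $u\in N$ differs from this one by translation by $uf$. By Lemma 1.5(ii), $N$ acts on $\int_Y\Psi(\Theta_f)$ through $\psi(uf)$. Hence, on its support,
$$W\Big(\int_{Y/S}1\Big)=\rho(D+\mathrm{div}f-2c)\otimes\int_Y\Psi(\Theta_f)\,[2\dim S].\qquad∎$$

Let $\mathcal V$ be $\omega^{-1}\mathcal E$ or $\omega^{-1}\mathcal E_h$. Put $V=H^0(\mathcal V)\to S$ and $t_{\mathcal V}=2\deg\mathcal V-2d$, so that $\int_{V/S}1=1[-t_{\mathcal V}]$. Let $\Phi\subset V$ be the locus of sections without zeros. For $\mathcal V=\omega^{-1}\mathcal E$, let $\Phi_e\subset\Phi$ be the locus where $hs$ has zero divisor $e$.

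**Proposition 3.5.** *For $m$ large:*

(i) *$W(\int_{(V\smallsetminus\Phi)/S}1)$ lies in degrees $\le t_{\mathcal V}-3$.*

(ii) *For $e\neq0$, $W(\int_{\Phi_e/S}1)$ lies in degrees $\le t_{\mathcal V}-2$.*

*Proof.* The space $J=H^0(\mathcal V|_D)$ is a tower of $2d$ affine lines over $S$. Let $Y\subset J$ be locally closed and $U$-stable, with $\mathrm{cd}\,Y\le2\dim J-2r$.

By Lemma 3.4, the preimage of $Y$ in $V$ contributes to $W$ in degrees $\le t_{\mathcal V}-2r$. If the elements of $Y$ vanish nowhere, Lemma 3.1 shows that the sections over $Y$ having a zero contribute in degrees $\le\max(t_{\mathcal V}-2r-3,\ 3m+\kappa)$. The second term is irrelevant for $m$ large, as $t_{\mathcal V}\ge4m-6d$.

For (i), apply this with $r=2$ to the elements of $J$ that vanish at a point of $D$, and with $r=0$ to the others.

For (ii), the condition defining $\Phi_e$ depends only on $h$ and $v=s|_D$. It forces $h(x)v(x)=0$ for some $x\in D$. In the bases (3.2),
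$$h=\begin{pmatrix}z^i&-\beta\\0&z^{a-i}\end{pmatrix}.$$
So this is a nontrivial algebraic condition on the coordinates $v(x)$ and $\beta(x)$, and we may take $r=1$. ∎

## 4. Factorization

For a rank two bundle $\mathcal E'$, let $\Phi(\mathcal E')$ be the space of nowhere vanishing maps $s:\omega\to\mathcal E'$. We identify such an $s$ with its image. Put $t=4m-4d$ and
$$\mathcal Q=\int_{\mathcal M_{2m}}\rho(\det g),\qquad\mathcal A=\int_{s\in\Phi(\mathcal E)}\mathcal K(\mathcal E,s),\qquad\mathcal R(D)=\int_{h\in\mathrm{Hk}_D}\int_{s\in\Phi(\mathcal E_h)}\mathcal K(\mathcal E_h,s).$$
The second copy of $G$ acts on $\mathcal A$ and on the complex $\mathcal R$ over $\mathrm{Div}^d$.

### 4.1. Unfolding

**Proposition 4.1.** *The complex $\mathcal R$ extends from $B_\omega\smallsetminus0$ to $B_\omega$, with $\mathcal R(0)$ in degrees $\le3m+\kappa$, in such a way that*
$$\mathcal Q\approx\int_{\eta\in B_\omega}\mathcal R(\eta)\otimes\Psi(\Theta_\eta)\,[d-2m]$$
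*as complexes of $P\times G$-representations.*

*Proof.* Over the classifying stack of $P$, the source of $g$ is an extension $0\to\mathcal I\to\mathcal E_0\to\mathcal O\to0$. Then $\det g$ is a section of $\mathcal J=\mathcal I^{-1}\det\mathcal E$. By Proposition 1.4(ii),
$$\rho(\det g)\approx\int_{\xi\in\mathrm{Ext}^1(\mathcal J,\omega)}\mathcal K(\mathcal E_\xi,\omega)\otimes\Psi(-\langle\xi,\det g\rangle)\,[2m-d],$$
where $\mathcal E_\xi$ is the extension with class $\xi$.

Fix $s_1=g|_{\mathcal I}$, and integrate over the torsor under $H^0(\mathcal E)$ of all $g$ extending $s_1$. By Proposition 1.4(i), the result is supported where $s_1\wedge\cdot:\mathcal E\to\mathcal J$ lifts to a map $h:\mathcal E\to\mathcal E_\xi$. The lift is unique, and it determines $s_1$.

On this locus, $hg:\mathcal E_0\to\mathcal E_\xi$ is a map of extensions. Put $\eta=-hs_1:\mathcal I\to\omega$. Then $-\langle\xi,\det g\rangle=\Theta_\eta$ and $\det h=\pm\eta$. The integral over $g$ contributes the shift $[2d-4m]$.

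We get the stated formula, with $\mathcal R(\eta)$ the integral of $\mathcal K(\mathcal E_\xi,\omega)$ over the pairs $(\xi,h)$ of determinant $\pm\eta$. For $\eta\ne0$ with divisor $D$, these are exactly the pairs $h\in\mathrm{Hk}_D$, $s\in\Phi(\mathcal E_h)$.

It remains to bound $\mathcal R(0)$. By Lemma 1.3(iii),
$$\mathcal R(0)[-2m]=\int_{s_1\ne0}\int_{s_2\in H^0(\mathcal E/s_1)}\rho(s_1\wedge s_2).$$
For a divisor $c$ of degree $a$, put $I(c,j)=\int_{f\in B_j}\rho(c+\mathrm{div}f)$. Lemma 2.1 and (2.3) show, by induction on $a$, that $I(c,j)$ lies in degrees $\le a+4d$ and vanishes when $j-a>2d$.

If $s_1$ has zero divisor $c$, then $a\le m$ and the inner integral is $I(c,2m-a)[-2a]$. It vanishes unless $a\ge m-d$. In that range it lies in degrees $\le3m+\kappa$, and the locus of such $s_1$ has $\mathrm{cd}\le2m+\kappa$. The bound follows. ∎

### 4.2. The Hecke property in top degree

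**Proposition 4.2.** *Let $m$ be large.*

(i) *$H^i(\mathcal A)=0$ for $i>t-2d$ and for $i=t-2d-1$. The module $\mathcal A^{\rm top}=H^{t-2d}(\mathcal A)$ is $A$-flat and compatible with reduction. For $A=k$, it is isomorphic to $\mathrm{Kir}(\bar\rho)\otimes\Lambda$ as a representation of $N$.*

(ii) *On $\mathrm{Div}^d$, we have $\mathcal H^i(\mathcal R)=0$ for $i>t+d$ and for $i=t+d-1$. There is a $G$-equivariant isomorphism $\mathcal H^{t+d}(\mathcal R)\approx\rho(D)\otimes\mathcal A^{\rm top}$.*

*Proof.* (i) For $A=k$, Proposition 2.5 gives an $N$-equivariant isomorphism
$$\mathcal A\simeq\mathcal K(\mathcal E,\mathcal L_0)\otimes\int_{\Phi(\mathcal E)}1 .$$
The first factor is $\mathrm{Kir}(\bar\rho)\otimes\Lambda$. By Lemma 3.1, used as in Proposition 3.5(i), the second differs from $1[2d-t]$ by constant complexes in degrees $\le t-2d-2$ and by complexes in degrees $\le3m+\kappa$.

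This proves (i) for $A=k$. It also shows that the top cohomology sheaf of $\widehat{\mathcal A}$ is $\bar\rho(f)$, in degree $t-3d$. For general $A$, the two neighbouring degrees vanish by (1.1). So $M\mapsto H^{t-2d}(\mathcal A\otimes^L_AM)$ is exact, which gives the remaining claims.

(ii) • *Step 1: two comparison maps.* Put
$$\mathcal B=\int_{s\in\Phi(\mathcal E)}\int_{h\in S_0(s)}\mathcal K(\mathcal E_h,s).$$
This is the part of the integral defining $\mathcal R$ over the closed locus where $s$ factors through $\mathcal E$. We construct, up to twists, $G$-equivariant maps over $\mathrm{Div}^d$
$$\mathcal R\xleftarrow{\ \gamma\ }\mathcal B[-2d]\xrightarrow{\ \mu\ }\rho(D)\otimes\mathcal A[-3d].$$

The map $\mu$ comes from Lemma 3.3 for $e=0$, followed by $\rho(D+\mathrm{div}f)\to\rho(D)\otimes\rho(f)$.

The map $\gamma$ is a Gysin map. Let $i:H^0(\omega^{-1}\mathcal E)\hookrightarrow H^0(\omega^{-1}\mathcal E_h)$, and put $\Xi=\mathrm{Ext}^1(\omega^{-1}(\mathcal E_h/\mathcal E),\omega)$. Restriction to $\xi=0$ gives
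$$i_*\int_\Xi1=\int_{\xi\in\Xi}\Psi\langle\xi,s\rangle\longrightarrow1 .\tag{4.3}$$
By Proposition 1.4, this becomes an isomorphism after integrating over all $s\in H^0(\omega^{-1}\mathcal E_h)$.

On the locus defining $\mathcal B$ we have $\mathcal E_h/\mathcal E=\mathcal J(D)/\mathcal J$, with $\mathcal J=\omega^{-1}\det\mathcal E$. So there $\int_\Xi1\approx1[-2d]$, as in Lemma 3.3. Tensoring (4.3) with $\mathcal K(\mathcal E_h,s)$ and integrating gives $\gamma$.

• *Step 2: the cones.* We claim that the transforms $\widehat{\ \ }$, for the second copy of $N$, satisfy:

(a) $\mathcal H^i(\widehat{\mathcal R})=0$ for $i>t$ and for $i=t-1$;

(b) the cones of $\widehat\gamma$ and $\widehat\mu$ lie in degrees $\le t-2$.

By (1.1) we may take $A=k$, and we may fix a geometric point $D$. Stratify $\mathrm{Hk}_D$ by the $S=S_c(\mathcal L_0)$. Over $S$, Proposition 2.5 replaces each Whittaker sheaf below by $\mathcal K(\mathcal E_h,\mathcal L_0(c))$, equivariantly for $N$. So we can use the functor $W$. Note that $t_{\mathcal V}=t$ for $\mathcal V=\omega^{-1}\mathcal E_h$, and $t_{\mathcal V}=t-2d$ for $\mathcal V=\omega^{-1}\mathcal E$.

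The contribution of $S$ to $\widehat{\mathcal R}$ is $W(\int_{\Phi(\mathcal E_h)}1)$. By Proposition 3.5(i), it maps to $W(1)[-t]$ with cone in degrees $\le t-3$. This proves (a).

The contribution of $S$ to $\widehat\gamma$ is $W$ applied to $\int_{\Phi_0}1[-2d]\to\int_{\Phi(\mathcal E_h)}1$. The corresponding map for the full spaces of sections is an isomorphism; in particular $\int_\Xi1$ is constant on $S$. So the cone is an extension of
$$W\Big(\int_{H^0(\omega^{-1}\mathcal E)\smallsetminus\Phi_0}1\Big)[-2d]\quad\text{by}\quad W\Big(\int_{H^0(\omega^{-1}\mathcal E_h)\smallsetminus\Phi(\mathcal E_h)}1\Big)[-1].$$
Both lie in degrees $\le t-2$, by Proposition 3.5.

By Lemmas 2.1 and 3.3, the cone of $\mu$ is a successive extension of the complexes
$$\int_{s\in\Phi(\mathcal E)}\int_{h\in S_e(s)}\mathcal K(\mathcal E_h,\omega(e))\,[-2d],\qquad0<e\le D.$$
The contribution of $S$ to the transform of such a complex is $W(\int_{\Phi_e}1)[-2d]$. It lies in degrees $\le t-2$ by Proposition 3.5(ii). This proves (b).

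• *Step 3: conclusion.* Since $\mathrm{cd}\,B_\omega\le d$, the cones of $\gamma$ and $\mu$ lie in degrees $\le t+d-2$. This gives the vanishing above $t+d$ and the isomorphism in degree $t+d$.

For $A=k$, (b) also gives $\mathcal H^t(\widehat{\mathcal R})\simeq\bar\rho(D)\otimes\bar\rho(f)$. By Proposition 2.4(i), the inverse transform of this sheaf lies in degree $d$ only. Together with (a), this gives $\mathcal H^{t+d-1}(\mathcal R)=0$. The same then holds for every $A$, by (1.1). ∎

### 4.3. Passage to étale cohomology

Put $i_0=6m-3d$. Combine Propositions 4.1, 4.2 and 2.4(i), noting that $\mathcal R(0)$ contributes to $\mathcal Q$ only in degrees $\le5m+\kappa$. We find that $H^i(\mathcal Q)=0$ for $i>i_0$ and for $i=i_0-1$. We also find that, as representations of $P\times G$,
$$H:=H^{i_0}(\mathcal Q_\infty)\simeq K\otimes_A\mathcal A^{\rm top}_\infty,\qquad K=\mathrm{Kir}(\rho)\otimes\delta .\tag{4.4}$$
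Here $\delta$ is the accumulated twist on $P$. The twist on $G$ has been absorbed into $\mathcal A^{\rm top}$.

Transposition of matrices is an automorphism of $\mathcal M_{2m}$ that preserves $\det$ and turns $(g_1,g_2)$ into $(\iota g_2,\iota g_1)$. So, as a representation of $1\times\iota P$, the module $H$ has the form $M'\otimes_AK^\iota$.

As $K$ is free over $A$, (4.4) shows that $\mathcal A^{\rm top}_\infty$ is a direct summand of this representation. By Proposition 2.4(iii), $\mathcal A^{\rm top}_\infty=M\otimes_AK^\iota$ for some $M$. Thus
$$H=M\otimes_A(K\boxtimes K^\iota),\qquad M=\mathrm{Hom}_{P\times\iota P}(K\boxtimes K^\iota,H).$$
The Frobenius of $\mathbb O_\infty$ commutes with $G\times G$, so it acts on $H$ through $M$.

Suppose $A=k$. Compare Fourier transforms in Proposition 4.2(i), at a $C$-point of $B_\omega$ with reduced divisor. This gives $M^{2^d}\simeq\Lambda_\infty^{2^d}$. Since $\mathrm{End}\,\Lambda_\infty=\mathcal O_C$ is local, $M\simeq\Lambda_\infty$. Its Frobenius is bijective, hence a unit times $\varphi$, and so $M$ is standard.

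For general $A$, the module $M$ is flat with this reduction. So it is standard, and $M^{\varphi=1}$ is free of rank one.

The sequence (1.2) now gives Theorem 0.1(i), together with an isomorphism of representations of $P\times\iota P$
$$H^{i_0}_{\text{ét},c}(\mathcal M_{2m},\rho^{(2m)})=H^{\varphi=1}\simeq K\boxtimes K^\iota .$$

The first copy of $G$ acts on the left side and commutes with $1\times\iota P$. By Proposition 2.4(iii), it acts through the factor $K$. This defines a smooth representation $\Pi(\rho)\otimes\delta\circ\det$ extending $K$. Likewise the second copy acts through $K^\iota$.

Transposition followed by the exchange of the two factors commutes with $P\times\iota P$, so it is a scalar. Hence the second representation is obtained from the first by $\iota$. Compatibility with change of $A$ holds because top cohomology is right exact.

This proves Theorem 0.1(ii) apart from admissibility. Theorem 0.2 follows from Proposition 2.4.

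### 4.4. Admissibility

By dévissage we may take $A=k$. We use Mann's solid formalism and its extension to classifying stacks [Man, HaM].

Recall from [HeM, §§4.4–4.5] that an object on $Y$ is *suave* if it is a left adjoint morphism from $Y$ to the point in the 2-category of kernels. We need these properties:

- suave objects form a thick subcategory;
- they are stable under invertible kernels, proper direct image and smooth pullback;
- suaveness can be checked on a smooth cover;
- on the point, suave means dualizable.

Let $\mathcal L$ be a line bundle of degree $>d$. By Proposition 1.4, the kernel $\Psi\langle\xi,v\rangle$ between $\mathrm{Ext}^1(\mathcal L,\omega)$ and $H^0(\mathcal L)$ is invertible. It sends the skyscraper at $0$, which is suave and self-dual, to $1$. So $H^0(\mathcal L)$ is cohomologically smooth.

Now take $\mathcal L=\omega^{-1}\det\mathcal E$, and apply the previous paragraph over $F'$ to the bundles $\mathcal L'$ of (2.2). As $\mathrm{Nm}$ is proper, $\mathrm{Nm}_!1$ is suave. The functor $R\Gamma(U^1,\chi\otimes-)$ is a direct summand of a finite Koszul complex, so $\bar\rho(f)$ is suave. Hence its Fourier transform $\mathcal K(\mathcal E_\xi,\omega)$ is suave on $\mathrm{Ext}^1(\mathcal L,\omega)$.

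The space $\Phi(\mathcal E)$ is an $\mathrm{SL}_2(F)$-torsor over the open semistable locus of $\mathrm{Ext}^1(\mathcal L,\omega)$. So for an open uniform pro-$p$ subgroup $G_0\subset\mathrm{SL}_2(F)$, the sheaf $\mathcal K$ is suave on $\Phi(\mathcal E)/G_0$.

The map $a:\Phi(\mathcal E)/G_0\to[*/G_0]$ is a smooth cover. Its dualizing complex comes from the base, because $\Phi(\mathcal E)$ is open in the smooth group $H^0(\omega^{-1}\mathcal E)$. Consider
$$\mathcal K\to a^!a_!\mathcal K\to a^!\mathcal A^{\rm top}[2d-t].$$
On $\Phi(\mathcal E)$ the sheaf $\mathcal K$ is constant and in degree $0$, by Propositions 2.4 and 2.5. Moreover $\Phi(\mathcal E)$ has the same top cohomology as $H^0(\omega^{-1}\mathcal E)$, whose integral is invertible. So this map is an isomorphism.

Therefore $\mathcal A^{\rm top}$ is suave on $[*/G_0]$. By §4.3, it equals $\Pi(\bar\rho)^\iota\otimes\Lambda$ there. The map $[*/G_0]\to*$ is cohomologically proper [HaM], so $R\Gamma(G_0,\Pi(\bar\rho)^\iota)\otimes_k\Lambda$ is dualizable. The $G_0$-invariants are thus finite-dimensional. This completes the proof of Theorem 0.1. ∎

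### 4.5. Proof of Corollary 0.3

The representations $\Pi(\rho/p^n)$ are flat, admissible and compatible. So their limit is the unit ball of an admissible Banach representation, and the factorization passes to the limit.

Suppose the Banach representations attached to $\rho$ and $\rho'$ are isomorphic. Scale the isomorphism so that it preserves unit balls and has nonzero reduction. By Proposition 2.4(ii), the reduction is an isomorphism. Then $\Pi(\rho/p^n)\simeq\Pi(\rho'/p^n)$ for all $n$. Theorem 0.2 gives $\rho/p^n\simeq\rho'/p^n$ for all $n$, hence $\rho\simeq\rho'$. ∎
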